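\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Special Lagrangians from tamed almost complex structures]{Special Lagrangians from tamed almost complex structures on hyperk\"ahler $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Thomas--Yau existence problem on K3 surfaces and flat $4$-tori. An almost calibrated Lagrangian is a pseudo-holomorphic subvariety for a tamed almost complex structure, and we deform that structure to an integrable one. Under a cohomological stability condition, which is automatic for a generic symplectic class, we prove that after an arbitrarily small generic change of flux the Lagrangian is Hamiltonian isotopic to a smooth special Lagrangian. The only possible exception occurs on K3 surfaces containing cuspidal rational curves, where the isotopy may instead converge to a singular special Lagrangian. No symmetry or smallness is assumed.
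\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $J$ be an almost complex structure on a closed $4$-manifold $M$. A symplectic form tames $J$ if it is positive on all complex lines, and a $2$-form is $J$-anti-invariant if it vanishes on all of them. Li and Zhang \cite{LZ} showed that, for every tamed $J$ on a rational $4$-manifold, the $J$-holomorphic subvarieties in a nef sphere class behave much like a linear system. They applied this to Donaldson's ``tamed to compatible'' question \cite{D}. That question has now been answered in general \cite{O}, and the comparison with linear systems was carried further in \cite{Z}.

Behind this comparison is the expectation that the subvarieties of a tamed $J$ are deformations of complex curves. The results supporting it, such as \cite{LZ, ST}, rely on automatic transversality \cite{HLS}, and hence on $c_1>0$. When $c_1=0$ the expectation is false: a K3 surface contains infinitely many homologous symplectic tori which are not smoothly isotopic \cite{FS}. We show that it is largely restored if $J$ has a suitable closed anti-invariant form. In this case it becomes a well known problem about special Lagrangians.

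From now on $M$ is a closed hyperk\"ahler $4$-manifold, that is, a K3 surface with a Ricci flat metric or a flat torus. Its complex structures are $I_1,I_2,I_3$, with K\"ahler forms $\omega_1,\omega_2,\omega_3$. Put $\omega=\omega_1$ and $\Omega=\omega_2+i\omega_3$. A \emph{Lagrangian} is a closed, connected, oriented, embedded surface $L$ with $\omega|_L=0$. Its angle $\theta_L$ is defined by $\Omega|_L=e^{i\theta_L}dA$. We call $L$ \emph{almost calibrated} if $\theta_L$ takes values in an interval of length less than $\pi$, and \emph{special} if $\theta_L$ is constant. Up to multiplying $\Omega$ by a phase, the almost calibrated Lagrangians are exactly the smooth connected $J$-holomorphic subvarieties, for those $J$ which are tamed by $\omega_2$ and make $\omega$ anti-invariant.

Thomas and Yau \cite{TY} conjectured that a stability condition gives a positive answer to the following question.

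\begin{question}\label{ty}
When is an almost calibrated Lagrangian Hamiltonian isotopic to a special Lagrangian?
\end{question}

One of their conditions excludes decompositions of $L$ as a connected sum of Lagrangians whose phases lie in the range of $\theta_L$. We use a cohomological version of it.

\begin{definition}\label{stable}
A \emph{splitting} of an almost calibrated Lagrangian $L$ is an expression $[L]=\sum_{i=1}^r m_iA_i$, with $r\ge2$, integers $m_i\ge1$ and $A_i\in H_2(M;\Z)$, such that
\begin{itemize}
\item $\omega(A_i)=0$, and $\Omega(A_i)$ is nonzero with argument in $[\min\theta_L,\max\theta_L]$;
\item $A_i\cdot A_i\ge-2$, and $A_i\cdot A_j\ge0$ for $i\ne j$;
\item either $A_i\cdot A_i=-2$ for some $i$, or $A_i\cdot A_j=1$ for some $i\neq j$.
\end{itemize}
We call $L$ \emph{stable} if it has no splitting.
\end{definition}

The Lagrangians near $L$ are graphs of small closed $1$-forms. The class $\varphi\in H^1(L;\R)$ of the form is called the flux. It determines the graph up to Hamiltonian isotopy, and we write $L_\varphi$ for any small graph of flux $\varphi$. \emph{Generic $\varphi$} means $\varphi$ in a residual subset of a neighborhood of $0$.

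Let $\hat\theta$ be the argument of $\Omega([L])$, and let $\hat I=\cos\hat\theta\, I_2+\sin\hat\theta\, I_3$. The special Lagrangians homologous to $L$ are smooth $\hat I$-holomorphic curves. By a \emph{cuspidal rational curve} we mean a singular $\hat I$-holomorphic curve homeomorphic to $S^2$.

\begin{theorem}\label{main}
Let $L$ be a stable almost calibrated Lagrangian. Suppose that $M$ contains no cuspidal rational curve of area at most $|\Omega([L])|$. Then for generic $\varphi$, the Lagrangian $L_\varphi$ is Hamiltonian isotopic, through almost calibrated Lagrangians, to a smooth special Lagrangian.

Without the assumption on cuspidal curves, for generic $\varphi$ there is such an isotopy $L_t$, $0\le t<1$, which converges as currents to a possibly singular special Lagrangian cycle.
\end{theorem}

A torus contains no rational curves, so the assumption on cuspidal curves concerns only K3 surfaces. In the following case stability is automatic.

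\begin{cor}\label{rankone}
If the classes in $H_2(M;\Z)$ annihilated by $\omega$ form a group of rank one, then every almost calibrated Lagrangian is stable, and Theorem \ref{main} applies to it.
\end{cor}

For spheres neither genericity nor the assumption on cuspidal curves is needed.

\begin{cor}\label{sphere}
A stable almost calibrated Lagrangian sphere is Hamiltonian isotopic to a smooth special Lagrangian.
\end{cor}

There is also an unknottedness theorem, with no stability hypothesis.

\begin{cor}\label{unknot}
Let $L$ and $L'$ be homologous almost calibrated Lagrangians of genus at least $2$. If $M$ is a K3 surface, assume that their class is primitive. Then $L$ and $L'$ are smoothly isotopic.
\end{cor}

These results follow from a description of everything that can go wrong. For a smooth function $f$ on $M$, put
$$J_f=\cos f\, I_2+\sin f\, I_3.$$

\begin{theorem}\label{structure}
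Let $L$ be a Lagrangian whose angle takes values in an interval $(\theta_-,\theta_+)$ of length less than $\pi$. For generic $\varphi$ there is a Hamiltonian isotopy $L_t$ of $L_\varphi$, through Lagrangians with angles in $(\theta_-,\theta_+)$, with one of the following properties.
\begin{enumerate}
\item It ends at a smooth special Lagrangian.
\item It converges to a $J_f$-holomorphic cycle with at least two irreducible components, where $f$ takes values in $(\theta_-,\theta_+)$. Either one component is a smooth sphere, or two components are smooth and meet transversally at exactly one point.
\item It converges to an $\hat I$-holomorphic cycle, one component of which is a cuspidal rational curve.
\end{enumerate}
\end{theorem}

Thomas and Yau proposed to answer Question \ref{ty} by mean curvature flow, and verified their conjecture in symmetric examples. Joyce \cite{J} refined the conjecture. In dimension four, Lotay and Oliveira \cite{LO} treated circle invariant Lagrangians in Gibbons--Hawking spaces, and Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} analyzed neck pinches of the flow. Wolfson \cite{W} found Lagrangian spheres in K3 surfaces whose classes have no special representative. We know of no earlier existence theorem in a given Hamiltonian class on a K3 surface without a symmetry or a smallness assumption.

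We do not prove the whole Thomas--Yau conjecture. We say nothing about the flow, our stability condition excludes numerical splittings whether or not they come from connected sums, and the flux is generic.

Our method is a continuity method for the angle. Such a method was proposed by Y.~Li \cite{Li}. The relation between the angle and the complex structures $J_f$ appears in \cite{LW}, and the local deformation theory is a variant of McLean's \cite{McL}. As in the symplectic isotopy problem \cite{ST}, the difficulty is to control degenerations, especially multiple components. The main new ingredient is an $L^1$ bound for the velocity of the deformation, which holds however degenerate the surface is. It shows that the surfaces have a unique limit, so that their periods pass to the limit. A relative form of the bound shows that the limit is never a multiple of a smooth curve. The periods then force the remaining limits into the list of Theorem \ref{structure}.

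Section 2 sets up the continuity path. Section 3 proves the speed estimate and its two consequences. Section 4 studies singular limits. Section 5 proves the results stated above.

\section{Pseudo-holomorphic subvarieties and almost calibrated Lagrangians}

Fix $L$ and $(\theta_-,\theta_+)$ as in Theorem \ref{structure}. After multiplying $\Omega$ by a phase we may assume that $[\theta_-,\theta_+]\subset(-\pi/2,\pi/2)$.

\subsection{Subvarieties and their properties}

\begin{lemma}\label{angle}
Let $f:M\to(\theta_-,\theta_+)$ be smooth. Then $J_f$ is tamed by $\omega_2$, and $c_1(J_f)=0$. An oriented surface is $J_f$-holomorphic if and only if $\omega$ vanishes on it and its angle is the restriction of $f$.
\end{lemma}

\begin{proof}
We have $\omega_2(v,J_fv)=\cos f\,|v|^2$, and $J_f$ is homotopic to $I_2$. Every orthonormal pair satisfies $\sum_j\omega_j(v,w)^2=1$. Thus $w=J_fv$ if and only if $(\omega_1,\omega_2,\omega_3)(v,w)=(0,\cos f,\sin f)$.
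\end{proof}

An irreducible subvariety $C$ is the image of a simple $J_f$-holomorphic map from a closed connected Riemann surface, its normalization. The genus $g(C)$ is that of the normalization. A cycle is a finite sum $Z=\sum m_iC_i$ of distinct irreducible subvarieties with $m_i\ge1$, and $|Z|=\bigcup C_i$. We use the following standard facts.

\begin{itemize}
\item \emph{Positivity and adjunction} \cite{MS}. The set $|Z|$ has finitely many singular points. Each intersection point of two distinct irreducible subvarieties contributes positively to their intersection number. Moreover $C\cdot C\ge 2g(C)-2$, with equality if and only if $C$ is smooth. In particular $C\cdot C\ge0$ unless $C$ is a smooth sphere.

\item \emph{Compactness} \cite{Ye}. Suppose $f_n\to f$ smoothly, and $L_n$ are smooth connected $J_{f_n}$-holomorphic surfaces in a fixed class. Then a subsequence converges to a stable $J_f$-holomorphic map $u:\Sigma_\infty\to M$ from a connected nodal curve. In particular, the currents $L_n$ converge to the cycle defined by $u$, and the inclusion of $L_n$ is uniformly close to the composition of $u$ with a map $L_n\to\Sigma_\infty$ collapsing circles.

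\item \emph{First variation} \cite{TY}. The mean curvature vector of a Lagrangian is $\vec H=I_1\nabla\theta_L$. Under a normal variation $I_1\nabla h$ the angle changes by $\Delta h$. Here $\nabla$ and $\Delta=\operatorname{div}\nabla$ are taken on the Lagrangian.
\end{itemize}

\subsection{The moduli space}

Fix an increasing diffeomorphism $\psi:\R\to(\theta_-,\theta_+)$. Let $G$ be a smooth function on $[0,1]\times M$ with
\begin{equation}\label{ends}
\psi(G(0,\cdot))|_L=\theta_L,\qquad G(1,\cdot)=0.
\end{equation}
For $c\in\R$ put
$$f_{t,c}=\psi\big(c+G(t,\cdot)\big),\qquad k=\partial_cf_{t,c}>0 .$$
A \emph{solution at time $t$} is a pair $(C,c)$, where $C$ is a Lagrangian with $\theta_C=f_{t,c}|_C$. Thus $(L,0)$ is a solution at time $0$, and a solution at time $1$ is special.

Let $(C_t,c(t))$ be a family of solutions with normal velocity $I_1\nabla h$. Differentiating the equation gives
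\begin{equation}\label{linear}
\mathcal Ph:=\Delta h-df(I_1\nabla h)=\partial_tf+k\,\dot c ,
\end{equation}
where $f=f_{t,c(t)}$, and $\partial_tf$ is the partial derivative with $c$ fixed.

The next lemma takes the place of automatic transversality.

\begin{lemma}\label{chart}
Near a given solution $(C,c_0)$ at time $t_0$, the solutions are smoothly parametrized by their time and their flux in $H^1(C;\R)$.
\end{lemma}

\begin{proof}
Write nearby Lagrangians as graphs of $\beta+dh$, with $\beta$ in a fixed space of representatives of $H^1(C;\R)$ and $\int_Ch=0$. The linearization of the equation in $(h,c)$ is, up to the sign of $h$, the map $(h,\gamma)\mapsto \mathcal Ph-\gamma k$. The elliptic operator $\mathcal P$ has index zero and no term of order zero. By the maximum principle its kernel consists of the constants, and the positive function $k$ is not in its image. So the linearization is an isomorphism on H\"older spaces. Apply the implicit function theorem and elliptic regularity.
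\end{proof}

\subsection{The continuity path}

For small $\varphi$, Lemma \ref{chart} gives a solution at time $0$ with flux $\varphi$ relative to $L$. We take it as our $L_\varphi$. By the same lemma it continues uniquely to a family of solutions $(L_t,c(t))$ with constant flux, that is, to a Hamiltonian isotopy. We call this family the \emph{path} of $(G,\varphi)$. Either it reaches $t=1$, or its maximal interval is $[0,T)$ for some $0<T\le1$. In the second case we say that it \emph{stops at $T$}.

\begin{lemma}\label{bounds}
Along the path, $|c(t)|$, the area and the mean curvature of $L_t$, and $k$ and $k^{-1}$ are uniformly bounded.
\end{lemma}

\begin{proof}
The integral $\int_{L_t}e^{if}dA$ has argument $\hat\theta$, and $L_t$ is connected. So $f=\hat\theta$ somewhere on $L_t$, and $|c(t)-\psi^{-1}(\hat\theta)|\le\sup|G|$. The area is at most $\omega_2([L])/\inf\cos f$, and $|\vec H|\le|df|$.
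\end{proof}

\section{The speed estimate}

In this section $K$ denotes constants which may change from line to line, but which depend only on the stated bounds and never on $t$.

\subsection{An estimate on surfaces with bounded mean curvature}

Embed $M$ isometrically in a Euclidean space. Let $S\subset M$ be a closed connected surface whose area and mean curvature are at most $\Lambda$. The Sobolev inequality of Michael and Simon \cite{MiS} gives
\begin{equation}\label{sobolev}
\Big(\int_Sv^2\Big)^{1/2}\le K\int_S\big(|\nabla v|+|v|\big)
\end{equation}
for all functions $v$. Apply it to characteristic functions and absorb the last term. We obtain $\delta,\kappa>0$, depending only on $M$ and $\Lambda$, such that every smooth domain $D\subset S$ satisfies
\begin{equation}\label{isop}
\area(D)\le\delta\quad\Longrightarrow\quad\area(D)^{1/2}\le\kappa\operatorname{length}(\partial D).
\end{equation}
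In particular $\area(S)>\delta$.

There is no uniform Poincar\'e inequality on such surfaces, since they may have thin necks or several nearly coincident sheets. Nevertheless the following holds. Its proof is a level set argument in the style of Maz'ya and Talenti.

\begin{prop}\label{speed}
Suppose that on $S$
$$\Delta h+X\cdot\nabla h=s+\gamma k,$$
where $\gamma$ is a constant, $|X|\le\Lambda$ and $\Lambda^{-1}\le k\le\Lambda$. Then
$$|\gamma|+\int_S|\nabla h|\le K\int_S|s|,$$
where $K$ depends only on $M$ and $\Lambda$.
\end{prop}

\begin{proof}
For a regular value $y\in(\min h,\max h)$ put
$$\ell(y)=\operatorname{length}\{h=y\},\quad \Phi(y)=\int_{h=y}|\nabla h|,\quad w(y)=\int_{h=y}|\nabla h|^{-1}.$$
These numbers are positive because $S$ is connected. By the Cauchy--Schwarz inequality, $\ell^2\le\Phi w$. By the coarea formula, the measure $\mu=w\,dy$ is dominated by the push forward of the area under $h$.

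We first show that
\begin{equation}\label{key}
\int\frac{w}{\ell}\,dy\le K.
\end{equation}
Cut $\R$ at finitely many points into at most $\Lambda/\delta+2$ open intervals, the preimage of each having area at most $\delta$. If $y<y'$ are regular values in one of these intervals, then \eqref{isop} gives
$$\mu\big((y,y')\big)\le\kappa^2\big(\ell(y)+\ell(y')\big)^2 .$$
So within this interval the set $\{\ell\le\lambda\}$ has $\mu$-measure at most $4\kappa^2\lambda^2$. The integral of $\ell^{-1}d\mu$ over the interval is therefore at most
$$\delta+\int_1^\infty4\kappa^2x^{-2}\,dx=\delta+4\kappa^2.$$
This proves \eqref{key}.

Changing the signs of $h$, $s$ and $\gamma$ if necessary, assume $\gamma\ge0$. Put
$$U(y)=\int_{h>y}|\nabla h|=\int_y^\infty\ell,\qquad \|s\|=\int_S|s|.$$
Integrating the equation over $\{h>y\}$ gives
\begin{equation}\label{flux}
\Phi(y)+\gamma\int_{h>y}k\le\Lambda U(y)+\|s\|.
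\end{equation}
Hence for almost every $y\in(\min h,\max h)$,
$$-U'=\ell\le\frac w\ell\,\Phi\le\frac w\ell\,\big(\Lambda U+\|s\|\big).$$
Since $U(\max h)=0$, Gronwall's inequality and \eqref{key} give $\Lambda U+\|s\|\le K\|s\|$. This bounds $\int_S|\nabla h|$. Finally, \eqref{flux} also holds for $y<\min h$, with $\Phi=0$, and then it bounds $\gamma$.
\end{proof}

\subsection{The limit cycle}

\begin{prop}\label{limit}
Suppose the path stops at $T$. As $t\to T$, the constants $c(t)$ converge to some $c_T$, and the currents $L_t$ converge to a $J_{f_{T,c_T}}$-holomorphic cycle $Z$. The set $|Z|$ is connected, and $L_t\to|Z|$ in the Hausdorff sense.
\end{prop}

\begin{proof}
By \eqref{linear}, Lemma \ref{bounds} and Proposition \ref{speed}, both $|\dot c|$ and $\int_{L_t}|\nabla h|$ are bounded. For a smooth $2$-form $\beta$,
$$\Big|\frac d{dt}\int_{L_t}\beta\Big|=\Big|\int_{L_t}\iota_{I_1\nabla h}\,d\beta\Big|\le K\sup|d\beta| .$$
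So $c(t)$ and the currents $L_t$ have limits. The other assertions follow by applying compactness to arbitrary sequences $t_n\to T$.
\end{proof}

\subsection{Multiples of a smooth subvariety}

\begin{prop}\label{multiple}
If the path stops at $T$, then $Z$ is not of the form $mC$ with $C$ smooth and $m\ge1$.
\end{prop}

\begin{proof}
Suppose that $Z=mC$. Then $(C,c_T)$ is a solution at time $T$. By Lemma \ref{chart} it lies in a smooth family of solutions $(C_t,c^0(t))$ with constant flux, defined for $t$ near $T$. Choose functions $q_t$ on $M$ whose Hamiltonian vector fields $I_1\nabla^Mq_t$ generate an isotopy $\chi_t$ with $\chi_T=\mathrm{id}$ and $\chi_t(C)=C_t$. We will show that $L_t=C_t$ for $t<T$ close to $T$. Then the path extends to time $T$, and beyond it if $T<1$, which is a contradiction.

For such $t$, the surface $L_t$ lies in a small tubular neighborhood of $C_t$. For $x\in L_t$ let $y$ be the nearest point of $C_t$. Let $d$ be the distance from $x$ to $y$, and let $\nu$ be the unit tangent of the geodesic from $y$ to $x$. We compare vectors at $x$ and $y$ by parallel transport. Let $\tau$ be the distance between the oriented planes $T_xL_t$ and $P=T_yC_t$. The angles of these planes are $f_{t,c(t)}(x)$ and $f_{t,c^0(t)}(y)$, and $k$ is bounded below. So at every point of $L_t$,
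\begin{equation}\label{cc}
|c(t)-c^0(t)|\le K(d+\tau).
\end{equation}

\emph{Step 1: the distance controls the tilt.} Let $\rho=d^2$, regarded as a smooth function on the tubular neighborhood, and let $\Pi$ be the orthogonal projection onto $P^\perp$. The ambient Hessian satisfies
$$\operatorname{Hess}\rho=2\Pi+O(d),\qquad \tr_P\operatorname{Hess}\rho=-2d\,\langle\vec H_{C_t},\nu\rangle+O(d^2).$$
The form $\omega_2$ is uniformly positive on both $T_xL_t$ and $P$, so $T_xL_t$ stays away from the plane $P$ with reversed orientation. Hence $\tr_{T_xL_t}\Pi\ge\epsilon\tau^2$ for a fixed $\epsilon>0$. It follows that on $L_t$
$$\Delta\rho\ge2\epsilon\tau^2+2d\,\langle\vec H_{L_t}-\vec H_{C_t},\nu\rangle-Kd(d+\tau).$$
The mean curvature vector of a solution is $I_1\nabla f$. This is a smooth function of $t$, $c$, the point and the tangent plane. So \eqref{cc} gives $|\vec H_{L_t}-\vec H_{C_t}|\le K(d+\tau)$, and therefore
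$$\Delta\rho\ge\epsilon\tau^2-K\rho .$$
Integrating this inequality, and applying Moser iteration with \eqref{sobolev}, we obtain
\begin{equation}\label{tilt}
\sup_{L_t}d^2+\int_{L_t}\tau^2\le K\int_{L_t}d^2 .
\end{equation}

\emph{Step 2: the relative velocity.} On a solution, the function $\mathcal P$ applied to the restriction of $q_t$ equals
$$\tr\operatorname{Hess}q_t+dq_t(\vec H)-df(I_1\nabla q_t),$$
where the trace is taken over the tangent plane. This is again a smooth function $W$ of $t$, $c$, the point and the tangent plane. By \eqref{linear} for $C_t$, the function $s=\partial_tf+k\dot c^0-W$ vanishes along $C_t$ when $c=c^0(t)$. So by \eqref{cc}, on $L_t$ with $c=c(t)$ we have $|s|\le K(d+\tau)$.

Let $I_1\nabla h$ be the normal velocity of $L_t$, and put $\tilde h=h-q_t|_{L_t}$. By \eqref{linear} for $L_t$,
$$\mathcal P\tilde h=s+k(\dot c-\dot c^0).$$
Proposition \ref{speed} and \eqref{tilt} give
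\begin{equation}\label{relative}
\int_{L_t}|\nabla\tilde h|\le K\int_{L_t}(d+\tau)\le K\Big(\int_{L_t}d^2\Big)^{1/2}.
\end{equation}

\emph{Step 3: conclusion.} Let $\rho_T$ be the squared distance to $C$, and put
$$E(t)=\int_{\chi_t^{-1}(L_t)}\rho_T\,\chi_t^*\omega_2 .$$
Since $\omega_2$ is uniformly positive on $L_t$, this is comparable to $\int_{L_t}d^2$. Up to a tangential field, the surface $\chi_t^{-1}(L_t)$ moves with velocity $d\chi_t^{-1}(I_1\nabla\tilde h)$. As $\chi_t^*\omega_2$ is closed, \eqref{tilt} and \eqref{relative} give
$$|E'(t)|\le K\int_{L_t}d^2+K\sup_{L_t}d\int_{L_t}|\nabla\tilde h|\le KE(t).$$
But $E(t)\to0$ as $t\to T$. Hence $E$ vanishes for all $t$ close to $T$, and $L_t=C_t$.
\end{proof}

\section{Singular limits}

In this section the path of $(G,\varphi)$ stops at $T$, and its limit is $Z=\sum m_iC_i$. We identify $H_1(L_t)$ with $H_1(L)$ along the isotopy.

\subsection{Transfer of loops and their periods}

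Let $\gamma\subset C_i$ be an embedded oriented loop avoiding the singular points of $|Z|$. Choose a closed annulus $A\subset C_i$ around $\gamma$, and a normal disc bundle $\pi:N\to A$ which meets $|Z|$ only in $A$. Let $\eta$ be a closed $1$-form Poincar\'e dual to $\gamma$ and supported in the interior of $A$. Then $\pi^*\eta$ extends by zero to a closed $1$-form with integral periods on a thin neighborhood $\mathcal U$ of $|Z|$.

For $t$ close to $T$ we have $L_t\subset\mathcal U$. Define the \emph{transfer} $\gamma^!\in H_1(L;\Z)$ to be the Poincar\'e dual of $\pi^*\eta|_{L_t}$. It does not depend on $t$. The map $\pi:L_t\cap N\to A$ has degree $m_i$. So $\gamma^!$ is represented by a cycle $\gamma^!_t\subset L_t\cap N$ which is homologous in $N$ to $m_i\gamma$. For the same reason,
\begin{equation}\label{product}
\gamma_1^!\cdot\gamma_2^!=m_i\,\gamma_1\cdot\gamma_2
\end{equation}
if both loops lie on $C_i$, where the right side is computed on the normalization. The product is zero if the loops lie on different components.

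\begin{lemma}\label{period}
There is a $2$-chain $B$ in $M$ with $\partial B=m_i\gamma-\gamma_L$, where $\gamma_L\subset L$ represents $\gamma^!$, such that $\int_B\omega=\varphi(\gamma^!)$.
\end{lemma}

Here we have fixed the sign of the flux so that $\varphi$ measures the $\omega$-area swept out by a loop.

\begin{proof}
Write $\omega=d\lambda$ on $N$, with $\lambda$ pulling back to zero on $A$. Consider
$$Q(t)=\int_{L_t}\lambda\wedge\pi^*\eta=\pm\int_{\gamma_t^!}\lambda .$$
The isotopy is Hamiltonian, so $Q'(t)=\pm\int_{L_t}dh\wedge\pi^*\eta=0$. By Proposition \ref{limit}, $Q(t)\to m_i\int_A\lambda\wedge\eta=0$. Thus $Q=0$, and a chain in $N$ from $\gamma^!_t$ to $m_i\gamma$ has zero $\omega$-area. Add to it the chain swept out by $\gamma_L$ on the way from $L$ through $L_\varphi$ to $L_t$.
\end{proof}

\subsection{Generic limits}

Fix one function satisfying \eqref{ends}. Let $\mathcal G$ be its translate by a separable Banach space of smooth functions vanishing at $t=0$ and $t=1$. We use Floer's $C_\varepsilon$ space \cite{MS}, chosen to contain a dense set of the functions supported in any open subset of $(0,1)\times M$.

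Let $\Sigma$ be a closed surface with $r$ components, where $r=1$ or $2$. A simple pseudo-holomorphic map $u:\Sigma\to M$, for some complex structure $j$ on $\Sigma$, is called \emph{defective} in the following two cases.
\begin{itemize}
\item[(a)] $r=1$, and $du(p)=0$ at some point $p$.
\item[(b)] $r=2$, and $u$ is immersed at points $p_1,p_2$ of the two components, with the same image point and the same tangent plane.
\end{itemize}

Let $u_0:\Sigma\to M$ be a smooth map with $u_0^*\omega=0$. If $u$ is uniformly close to $u_0$ and $u^*\omega=0$, define $\Per(u)\in H^1(\Sigma;\R)$ by integrating $\omega$ over the cylinders swept out by loops under the short homotopy from $u_0$ to $u$. Countably many choices of $(\Sigma,u_0)$ suffice to cover all such maps $u$, and we fix these choices.

\begin{lemma}\label{meagre}
Fix $\Sigma$ and $u_0$.
\begin{enumerate}
\item The pairs $(G,\Per(u))$, where $u$ is defective for some $J_{f_{t,c}}$ with $0<t<1$, form a meagre subset of $\mathcal G\times H^1(\Sigma;\R)$.
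\item Suppose each component of $\Sigma$ has positive genus. Then the classes $\Per(u)$, where $u$ is defective for $\hat I$, form a meagre subset of $H^1(\Sigma;\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By separability it suffices to work near one defective map. Consider the Cauchy--Riemann equation together with the conditions in (a) or (b). The unknowns are $G,t,c,j,u$ and the marked points, modulo reparametrization, in the usual Banach setting \cite{MS}.

Let $b=\dim H^1(\Sigma;\R)$. Since $c_1=0$, simple maps have real expected dimension $b-2r$. The parameters $(t,c)$ add $2$. In case (a) the marked point adds $2$, and there are $4$ conditions. In case (b) the marked points add $4$, and there are $6$ conditions. So for fixed $G$ the system has index $b-2r$.

We claim that the linearization, with $G$ included as a variable, has cokernel of dimension at most $r$. A functional annihilating its image consists of a distribution $\zeta$ on $\Sigma$ and multipliers for the conditions at the marked points. Away from these points, $\zeta$ solves the adjoint Cauchy--Riemann equation and has the unique continuation property. If it vanishes there, then the whole functional vanishes. Indeed, at a marked point one can prescribe independently the value of a variation $\xi$, its complex linear derivative, and any finite jet of its image under the linearized operator. So the functional is determined by the restriction of $\zeta$ to one small disc $D_i$ in each component. Choose $D_i$ away from the marked points, so that $u$ embeds it and $u^{-1}(u(D_i))=D_i$.

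By invariance under reparametrization, the functional annihilates all variations of $j$ supported in $D_i$. So over $D_i$ it involves only the normal part of the equation. This part consists of the two real equations
$$u^*\omega=0,\qquad u^*(\cos f\,\omega_3-\sin f\,\omega_2)=0.$$
Thus $\zeta|_{D_i}$ is a pair of functions $(\zeta_1,\zeta_2)$. A variation $\dot G$ does not affect the first equation, and changes the second by $-k\dot G\,dA$. Hence $\zeta_2=0$. It follows that $\int\zeta_1\,d(u^*\iota_\xi\omega)=0$ for all $\xi$ supported in $D_i$, so $\zeta_1$ is constant. This proves the claim.

Compose the system with a projection onto the image of its linearization. The zero set of the new system is locally a Banach manifold containing all nearby defective maps. Extend $\Per$ to it by using a fixed basis of loops. On this manifold, $(G,\Per)$ is a Fredholm map of index at most
$$(b-2r)+r-b=-r<0.$$
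Its image is meagre by the Sard--Smale theorem \cite{Sm}.

(2) Since $\hat I$ is integrable, the defective maps are parametrized by countably many complex manifolds carrying holomorphic families. Let $\hat\Omega$ be the $\hat I$-holomorphic symplectic form with real part $\omega$. A tangent vector $\xi$ to such a family gives a holomorphic $1$-form $\alpha=u^*\iota_\xi\hat\Omega$ on $\Sigma$, and $d\Per(\xi)=[\operatorname{Re}\alpha]$.

In case (a), $\alpha(p)=0$. In case (b), $\xi(p_1)-\xi(p_2)$ lies in the common tangent line, so $\alpha(p_1)$ and $\alpha(p_2)$ agree on that line. In positive genus the canonical system has no base points, so each of these is a nontrivial linear condition on $\alpha$. The map $\alpha\mapsto[\operatorname{Re}\alpha]$ is an isomorphism onto $H^1(\Sigma;\R)$. So $d\Per$ is nowhere surjective. By Sard's theorem the image is a countable union of compact sets of measure zero.
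\end{proof}

A \emph{small circle} is the boundary of a small disc in one branch of $|Z|$ at a singular point.

\begin{prop}\label{generic}
There is a $G\in\mathcal G$ such that the following holds for generic $\varphi$. If the path stops at $T$, then
\begin{enumerate}
\item $\gamma^!=0$ for every small circle $\gamma$;
\item every component of $Z$ is immersed, except possibly those of genus zero when $T=1$;
\item any two smooth components of positive genus are transverse.
\end{enumerate}
\end{prop}

\begin{proof}
A small circle bounds a disc in $|Z|$, on which $\omega$ vanishes. By Lemma \ref{period}, $\varphi(\gamma^!)$ lies in the countable group $\omega(H_2(M,L;\Z))$. So (1) holds for all $\varphi$ outside a countable union of affine hyperplanes.

Suppose that (2) or (3) fails. Then the normalization of one or two components is a defective map $u:\Sigma\to M$. It is close to one of the chosen maps $u_0$. Choose loops $\gamma_1,\dots,\gamma_b$ forming a basis of $H_1(\Sigma)$ and avoiding the preimages of the singular points. By \eqref{product} their transfers are linearly independent.

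Join the chain of Lemma \ref{period} to the cylinders defining $\Per$. If $\gamma_n$ lies on $C_i$, this shows that
$$\varphi(\gamma_n^!)-m_i\Per(u)(\gamma_n)$$
is the $\omega$-area of a chain whose boundary is a cycle in $L$ plus the image under $u_0$ of a cycle in $\Sigma$. Since $\omega$ vanishes on $L$ and $u_0^*\omega=0$, such areas form a countable set, which does not depend on $G$ or $\varphi$. Hence $\Per(u)=\mathcal A(\varphi)$, where $\mathcal A$ belongs to a fixed countable family of surjective affine maps $H^1(L;\R)\to H^1(\Sigma;\R)$.

If $T=1$, the limiting function $f$ is constant. It equals $\hat\theta$, because $Z$ is homologous to $L$. So Lemma \ref{meagre} applies whether $T<1$ or $T=1$. Preimages of meagre sets under $\mathrm{id}\times\mathcal A$ are meagre. Thus the pairs $(G,\varphi)$ for which (2) or (3) fails lie in a meagre subset of $\mathcal G\times H^1(L;\R)$. By the Kuratowski--Ulam theorem, this set has a meagre slice for some $G$.
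\end{proof}

\subsection{The limit is a tree}

Let $\Gamma$ be the graph with one vertex for each component of $Z$ and one for each singular point of $|Z|$. Each local branch at a singular point gives an edge, joining that point to the component containing the branch. The graph is connected. The following argument is modeled on the covering proofs of connectedness theorems for divisors.

\begin{prop}\label{tree}
Suppose that $\gamma^!=0$ for every small circle, and that no component of $Z$ is a smooth sphere. Then $\Gamma$ is a tree.
\end{prop}

\begin{proof}
Suppose that some edge lies on a cycle of $\Gamma$, and let $\gamma$ be the small circle in the corresponding branch. The form $\pi^*\eta$ defines an infinite cyclic covering $\tilde{\mathcal U}\to\mathcal U$. Let $\sigma$ generate its deck group. Some loop in $|Z|$ crosses $\gamma$ exactly once, so the preimage of $|Z|$ is connected. The normalization of each component lifts to $\tilde{\mathcal U}$, because $\gamma$ bounds a disc in its normalization.

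Since $\gamma^!=0$, the surface $L_t$ also lifts for $t$ close to $T$, and its lifts are pairwise disjoint. By compactness, along a sequence $t_n\to T$ the inclusion of $L_{t_n}$ is homotopic in $\mathcal U$ to a limiting stable map composed with a collapsing map. So the stable map lifts too. We obtain a compact pseudo-holomorphic cycle $\tilde Z$ in $\tilde{\mathcal U}$ with connected support, which projects to $Z$ and is homologous to a lift of $L_{t_n}$. Therefore
\begin{equation}\label{zero}
\tilde Z\cdot\sigma^j\tilde Z=0\qquad\text{for all }j\neq0 .
\end{equation}

Let $j$ be the largest integer for which $|\tilde Z|$ meets $\sigma^j|\tilde Z|$. The translates of $|\tilde Z|$ cover the connected preimage of $|Z|$, so $j\ge1$.

Suppose that $B$ is a common component of $\tilde Z$ and $\sigma^j\tilde Z$. If $B$ met $\sigma^eB$ for some $e>0$, then $|\tilde Z|$ would meet $\sigma^{j+e}|\tilde Z|$, contrary to the choice of $j$. So $B$ is disjoint from its translates. Then $B\cdot B=C_i\cdot C_i\ge0$, where $C_i$ is its image.

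Thus every term in the expansion of \eqref{zero} is nonnegative, and so every term is zero. By positivity, no component of $\tilde Z$ meets a different component of $\sigma^j\tilde Z$. The two supports are connected and they intersect, so both consist of the same single component $B$. But then $\sigma^jB=B$, which is impossible for a compact set.
\end{proof}

\section{Special Lagrangians from stable Lagrangians}

\subsection{Proof of Theorem \ref{structure}}

Take $G$ and $\varphi$ as in Proposition \ref{generic}. If the path reaches $t=1$, we are in case (1). Suppose that it stops at $T$, with limit $Z$.

If some component of $Z$ is a smooth sphere, then by Proposition \ref{multiple} it is not the only component. This is case (2).

Otherwise $\Gamma$ is a tree, by Proposition \ref{tree}. So the normalization map of each component is injective, and two components have at most one common point. A singular component is therefore not immersed. By Proposition \ref{generic}(2), it can occur only if it has genus zero and $T=1$. It is then a cuspidal rational curve, and this is case (3).

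In the remaining case all components are smooth and of positive genus. By Proposition \ref{multiple} there are at least two. Since $|Z|$ is connected, two of them meet. They have exactly one common point, and they are transverse there by Proposition \ref{generic}(3). This is case (2). \qed

\subsection{Proof of Theorem \ref{main}}

Start with any interval $(\theta_-,\theta_+)$ as in Section 2. Consider the classes $A\in H_2(M;\Z)$ such that
$$\omega(A)=0,\qquad A\cdot A\ge-2,\qquad 0<\omega_2(A)\le\omega_2([L]),$$
and $\Omega(A)$ has argument in $(\theta_-,\theta_+)$. The forms $\omega_1,\omega_2,\omega_3$ span the self-dual harmonic forms, so the self-dual part of $A$ is bounded. Since $A\cdot A\ge-2$, its anti-self-dual part is bounded too. So there are only finitely many such classes. Shrink the interval around $[\min\theta_L,\max\theta_L]$, so that for each class which remains, the argument of $\Omega(A)$ lies in this closed interval.

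Now apply Theorem \ref{structure}. In case (2), the classes of the components are among those just considered, because $\Omega([C_i])=\int_{C_i}e^{if}dA$. By positivity and adjunction they form a splitting of $L$. So stability excludes case (2).

In case (3) the limit is an $\hat I$-holomorphic cycle, that is, a special Lagrangian cycle. Its area is $|\Omega([L])|$, and it contains a cuspidal rational curve. Both assertions of the theorem follow. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{rankone}]
Let $A$ generate the group, with $[L]=mA$ and $m\ge1$. By the condition on arguments, every class in a splitting is a positive multiple of $A$. So a splitting can exist only if $m\ge2$. In that case $m^2A\cdot A=2g(L)-2\ge-2$ gives $A\cdot A\ge0$. The intersection form of $M$ is even. So no multiple of $A$ has square $-2$, and no two multiples have product $1$.
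\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
Here $H^1(L;\R)=0$, so $L_\varphi=L$. Choose the interval as in the proof of Theorem \ref{main}, and suppose that the path stops. Since $Z\cdot Z=-2$, some component has negative square, and so is a smooth sphere. By Proposition \ref{multiple} there is another component. This gives a splitting of $L$, contrary to stability.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unknot}]
Write $[L]=mA$ with $A$ primitive and $m\ge1$. Then $A\cdot A>0$. Multiply $\Omega$ by a phase so that $\hat\theta=0$. Thus $[\omega_1]$ and $[\omega_3]$ annihilate $A$.

By the local Torelli theorem and Yau's theorem, we can perturb the hyperk\"ahler structure slightly so that $([\omega_1],[\omega_3])$ becomes a very general orthogonal pair of equal square annihilating $A$. On a torus this is linear algebra. For the new structure, $\omega$ annihilates no integral classes other than the multiples of $A$, and $(M,\hat I)$ is a very general surface polarized by $A$.

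The new form $\omega$ restricts to a small exact form on each of $L$ and $L'$. By Moser's argument, small isotopies make both surfaces Lagrangian again. They remain almost calibrated, and they are stable by Corollary \ref{rankone}.

If $M$ is a torus, it has no rational curves. If $M$ is a K3 surface, then $m=1$, and every curve of area at most $|\Omega(A)|$ lies in the class $A$. By a theorem of Chen \cite{Ch}, all rational curves in the primitive class of a general polarized K3 surface are nodal. So in both cases Theorem \ref{main} shows that $L$ and $L'$ are smoothly isotopic to smooth $\hat I$-holomorphic curves in the class $mA$.

The effective divisors in this class form a projective space on a K3 surface, and a projective bundle over $\operatorname{Pic}^0$ on a torus. The smooth divisors form a Zariski open subset, which is connected. So the two curves are isotopic.
\end{proof}

\begin{thebibliography}{MiS}

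\bibitem[Ch]{Ch} X. Chen, \emph{A simple proof that rational curves on K3 are nodal}, Math. Ann. 324 (2002).

\bibitem[D]{D} S. K. Donaldson, \emph{Two-forms on four-manifolds and elliptic equations}, in Inspired by S. S. Chern, World Scientific, 2006.

\bibitem[FS]{FS} R. Fintushel and R. Stern, \emph{Symplectic surfaces in a given homology class}, J. Differential Geom. 52 (1999).

\bibitem[HLS]{HLS} H. Hofer, V. Lizan and J.-C. Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. 7 (1997).

\bibitem[J]{J} D. Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. 2 (2015).

\bibitem[LW]{LW} N. C. Leung and T. Y. H. Wan, \emph{Hyper-Lagrangian submanifolds of hyperk\"ahler manifolds and mean curvature flow}, J. Geom. Anal. 17 (2007).

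\bibitem[LZ]{LZ} T.-J. Li and W. Zhang, \emph{Almost K\"ahler forms on rational $4$-manifolds}, arXiv:1210.2377.

\bibitem[Li]{Li} Y. Li, \emph{Thomas--Yau conjecture and holomorphic curves}, arXiv preprint, 2022.

\bibitem[LO]{LO} J. Lotay and G. Oliveira, \emph{Special Lagrangians, Lagrangian mean curvature flow and the Gibbons--Hawking ansatz}, J. Differential Geom. 126 (2024).

\bibitem[LSS]{LSS} J. Lotay, F. Schulze and G. Sz\'ekelyhidi, \emph{Neck pinches along the Lagrangian mean curvature flow of surfaces}, arXiv preprint, 2022.

\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem[McL]{McL} R. C. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998).

\bibitem[MiS]{MiS} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).

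\bibitem[O]{O} OpenAI, \emph{Taming implies compatibility on four-manifolds}, preprint, 2026, github.com/openai/math.

\bibitem[ST]{ST} B. Siebert and G. Tian, \emph{On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. 161 (2005).

\bibitem[Sm]{Sm} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87 (1965).

\bibitem[TY]{TY} R. P. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. 10 (2002).

\bibitem[W]{W} J. Wolfson, \emph{Lagrangian homology classes without regular minimizers}, J. Differential Geom. 71 (2005).

\bibitem[Ye]{Ye} R. Ye, \emph{Gromov's compactness theorem for pseudo holomorphic curves}, Trans. Amer. Math. Soc. 342 (1994).

\bibitem[Z]{Z} W. Zhang, \emph{Moduli space of $J$-holomorphic subvarieties}, arXiv:1601.07855.

\end{thebibliography}

\end{document}
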